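\documentclass[11pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate]{label=\textup{(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{reminders}[theorem]{Reminders}
\newtheorem{notations}[theorem]{Notations}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
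\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\sK}{\mathsf K}
\newcommand{\sM}{\mathsf M}
\newcommand{\Sm}{\mathsf{Sm}}
\newcommand{\D}{\mathrm D}
\newcommand{\Q}{\mathrm Q}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\Darb}{\widehat{\mathrm{Darb}}}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Fact}{Fact}
\DeclareMathOperator{\dCrit}{dCrit}
\DeclareMathOperator{\Crys}{Crys}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\DMod}{DMod}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Form}{Form}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\Ac}{Ac}
\DeclareMathOperator{\Cliff}{Cliff}
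\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Ori}{Or}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\MC}{MC}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Gluing matrix factorizations on Artin stacks]{Gluing matrix factorizations on $(-1)$-shifted symplectic Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a $(-1)$-shifted symplectic derived Artin stack over $\C$. We show that categorical orientation data on $X$ determine a dualizable crystal of $2$-periodic dg-categories which restricts to matrix factorizations on Darboux charts. No isotopy relation is imposed. We assume no quasi-projectivity, no presentation as a quotient and no condition on stabilizers, and higher stacks are allowed. This strengthens a theorem of Hennion--Holstein--Robalo, who glued these categories up to isotopy on Deligne--Mumford stacks.

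We also show that a square root of the canonical bundle does not suffice: there is an oriented projective $(-1)$-shifted symplectic scheme on which matrix factorizations admit no gluing compatible with the action of functions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A $(-1)$-shifted symplectic derived scheme is locally the derived critical locus of a function $f$ on a smooth scheme $U$ \cite{BBJ}. Given a square root of its canonical bundle, the perverse sheaves of vanishing cycles of these local models can be glued \cite{BBDJS}. The $2$-periodic categories of matrix factorizations $\MF^\infty(U,f)$ categorify vanishing cycles. The problem of gluing them goes back to Kontsevich--Soibelman, Joyce and To\"en; see \cite{KS} and \cite[\S1.1]{Tod}. Toda \cite{Tod} constructed a $\C^*$-equivariant version for shifted cotangent stacks of quasi-smooth stacks.

The most general result in the literature known to us is due to Hennion, Holstein and Robalo \cite{HHR1,HHR2}. On a Deligne--Mumford stack with three pieces of orientation data, they glue the categories $\MF^\infty(U,f)$ after identifying functors that lie in a common $\A^1$-family. Their theorem leaves three questions:
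\begin{enumerate}[label=(\arabic*)]
\item Can one glue without this identification? This is the open problem stated in \cite[\S1.1]{HHR2}.
\item Can one glue on Artin stacks, such as the stack of all perfect complexes on a Calabi--Yau threefold?
\item Is the third piece of orientation data, which plays no role for perverse sheaves, really needed?
\end{enumerate}

\subsection{In this paper}
We answer all three questions affirmatively.

\begin{theoremA}[see Theorem \ref{main}]
Let $X$ be a $(-1)$-shifted symplectic derived Artin $n$-stack, locally of finite presentation over $\C$. Let $\sigma$ be categorical orientation data on $X$ \textup(Definition \ref{deforientation}\textup), consisting of
\begin{itemize}
\item a locally constant function on $X$, of which only the parity matters;
\item a square root of $K_X=\det\LL_X$;
\item a trivialization of the resulting class $\beta_3\in H^3(X,\Z/2)$.
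\end{itemize}
Then $X$ carries a dualizable crystal of $2$-periodic dg-categories $\sM_{X,\sigma}$, compatible with \'etale symplectic maps, with the following properties.
\begin{enumerate}
\item On every chart $\dCrit([U/G],f)\to X$ it is $\MF^\infty([U/G],f)$, twisted by the Clifford category that compares $\sigma$ with the canonical orientation of the chart. These equivalences are natural in the chart and compatible with adding quadratic forms.
\item Up to such a twist, its fiber at any $x\in X(\C)$ is the category of modules over a $2$-periodic $A_\infty$-deformation of $\Sym(H^{\le0}(\TT_x)[-1])$. It is monadic over matrix factorizations of the formal potential on $H^0(\TT_x)$.
\end{enumerate}
If no orientation is chosen, the crystal exists on the stack of all orientations.
\end{theoremA}

For Deligne--Mumford stacks, the orientation data of \cite{HHR2} provide ours (Lemma \ref{describeorientation}). So Theorem A lifts the main theorem of \cite{HHR2} to an actual crystal of categories. It also implies isotopy invariance of matrix factorizations (Corollary \ref{openquestion}).

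\begin{theoremB}[see Theorem \ref{counterexample}]
There is a $(-1)$-shifted symplectic derived scheme $X$, with projective truncation of dimension two, such that $K_X$ has a square root but no \'etale sheaf of $2$-periodic dg-categories on $X$ is locally equivalent to matrix factorizations on Darboux charts compatibly with the action of functions.
\end{theoremB}

Thus the gluing conjecture holds on all Artin stacks with the three-part orientation data, and fails with a square root of $K_X$ alone.

Our construction does not start from Darboux charts. Choose a strict model of the tangent complex of $X$. The formal neighborhoods of the points of $X$ are then described by a solution of the classical master equation. After $2$-periodization this solution becomes a homotopy Poisson structure. Kontsevich's formality morphism quantizes it to a curved $A_\infty$-algebra, whose modules form a crystal of categories.

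The main point is that this crystal also has a connection along changes of the strict model. Isotopy invariance therefore becomes a \emph{property}, with no higher coherences to supply, and it can be checked on strata. On a stratum the tangent complex has a minimal model, and the property follows from a unipotence argument.

Several ingredients are borrowed. Dividing by quadratic forms and isotopies, and the three obstruction classes, come from \cite{HHR1,HHR2}. Our description of formal neighborhoods is a version of the formal localization of \cite{CPTVV}; see also \cite{CCN}. Formality and its globalization by formal geometry are due to Kontsevich \cite{Kon}, and the graded version to Cattaneo--Felder \cite{CF}. Seidel \cite{Sei} and Efimov \cite{Efi} used formality to describe matrix factorizations at a point. We treat curved modules as in \cite{Pos}. One categorical level lower, Pridham \cite{Pri} obtained vanishing cycles from deformation quantization.

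\begin{remark}
We fix Kontsevich's formality morphism and do not study how $\sM_{X,\sigma}$ depends on it. We prove a Thom--Sebastiani formula only for quadratic summands. Theorem B shows that the third orientation datum cannot be dropped in general; we do not claim that it is necessary for each individual $X$.
\end{remark}

\subsection{Outline}
Section \ref{seccrystals} attaches crystals of categories to curved $A_\infty$-algebras. Section \ref{secdarboux} proves a formal Darboux lemma in families. In Section \ref{secquant} we quantize and compare the result with matrix factorizations. Theorem A is proved in Section \ref{secgluing}. The proof of Theorem B, in Section \ref{seccounter}, can be read independently.

\subsection{Conventions and notations}

\begin{notations}
We work over $\C$, with cohomological gradings, and fix $\sqrt{-1}$.
\begin{enumerate}
\item We write $\Lambda=\C[\beta^{\pm1}]$ with $|\beta|=2$. A $2$-periodic category is a $\Lambda$-linear stable $\infty$-category, presentable except in Section \ref{seccounter}.
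\item $\Sm$ is the category of smooth affine schemes. A \emph{presheaf} is a presheaf of (possibly large) $\infty$-groupoids on $\Sm$. A derived stack defines a presheaf through its points.
\item $\Omega_M$ is the de Rham algebra of $M\in\Sm$. We write $\Delta^n\cong\A^n$ for the algebraic simplex, $(\Omega_n,d_\Delta)$ for its de Rham algebra, and $s$ for the coordinate on $\Delta^1$.
\item We use without comment that any complex of projective modules on $M\in\Sm$ is homotopically projective, since $\cO_M$ has finite global dimension.
\end{enumerate}
\end{notations}

\begin{notations}[Charts]\label{charts}
A \emph{chart} of $X$ is a formally \'etale symplectic map $\dCrit([U/G],f)\to X$. Here $U$ is a smooth affine scheme or formal scheme, $G$ is an affine algebraic group acting on $U$, and $f$ is an invariant function vanishing on the reduced critical locus. \'Etale charts with $G$ trivial are called \emph{Darboux charts}.

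We model $\MF^\infty(U,f)$ by factorizations of $\beta f$ with projective components of arbitrary rank, taken with support on $U_{\mathrm{red}}$ if $U$ is formal. Orlov's theorem identifies this $\QCoh(U)\otimes\Lambda$-linear category with the ind-coherent model of \cite{HHR2}; see \cite{Orl,Pre,BRTV}.
\end{notations}

\section{Sheaves of categories}\label{seccrystals}

\subsection{Reminders on crystals of categories}

\begin{reminders}\label{remcrystals}
For a separated scheme $Y$ of finite type, put
\[\D(Y)=\QCoh(Y_\dR)\otimes\Lambda,\qquad \Q(Y)=\QCoh(Y)\otimes\Lambda.\]
A \emph{crystal} on $Y$ is a presentable $\D(Y)$-module category. Crystals form an $\infty$-groupoid $\Crys(Y)$. For a stack $X$, set $\Crys(X)=\lim_{Y\to X}\Crys(Y)$.

Since $Y_\dR$ is $1$-affine \cite[Thm.~2.6.3]{Gai}, crystals are the same as sheaves of $2$-periodic categories on the de Rham stack. In particular they satisfy \'etale descent. For $M\in\Sm$, every affine point of $M_\dR$ lifts to $M$. Hence $-\otimes_{\D(M)}\Q(M)$ is conservative and detects dualizability.
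\end{reminders}

\begin{lemma}\label{smoothtest}
We have $\Crys(X)\simeq\lim_{M\to X}\Crys(M)$, where $M$ runs over $\Sm$. Dualizability can be tested on these $M$.
\end{lemma}

\begin{proof}
Let $Y_0\to Y$ be proper and surjective, with \v Cech nerve $Y_\bullet$. By the K\"unneth formula and Kashiwara's lemma, $\D(Y_n)$ is the $(n+1)$-st tensor power of $\D(Y_0)$ over $\D(Y)$. The pullback functors in any descent datum $\cC^\bullet$ have $\D(Y)$-linear left adjoints. So $\Tot\cC^\bullet$ is also a colimit of $\D(Y)$-modules, and commutes with tensor products. With proper descent for $D$-modules \cite[Prop.~3.2.2]{GR}, this gives
\[\cC\simeq\Tot(\cC\otimes_{\D(Y)}\D(Y_\bullet)),\qquad (\Tot\cC^\bullet)\otimes_{\D(Y)}\D(Y_0)\simeq\Tot\cC^{\bullet+1}\simeq\cC^0.\]
Thus the symmetric monoidal categories of $\D(Y)$-modules satisfy proper descent, and form a cdh sheaf.

Such a sheaf is hypercomplete \cite[\S2]{EHIK}. A hypercomplete sheaf is right Kan extended from any basis of the site \cite[App.~A]{Aok}, and $\Sm$ is a basis by resolution of singularities. Finally, dualizability in a limit of symmetric monoidal categories is checked termwise.
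\end{proof}

So a crystal on $X$ is a map of presheaves $X\to\Crys$.

For any $\cC$, the pullback $\cC\to\cC\otimes\DMod(\Delta^n)$ is fully faithful with a continuous right adjoint. We call the objects of its image \emph{constant}. Constancy means that the counit is invertible. It is therefore preserved by $F\otimes\Id$ for every continuous functor $F$, and detected by $F\otimes\Id$ when the latter is conservative.

\subsection{Weakly curved algebras}

\begin{definition}\label{defcurved}
Let $M\in\Sm$, let $V$ be a graded vector bundle of finite rank in degrees $\le0$, and put $A=\Sym(V[-1])\otimes\Lambda$. A \emph{weakly curved algebra} is a strictly unital curved $A_\infty$-structure $(m_k)_{k\ge0}$ on $\cA=\Omega_M\otimes_{\cO_M}A$, over the dg-algebra $\Omega_M\otimes\Lambda$, with $m_0\in\Omega_M^{>0}\cA$. It induces an uncurved $A_\infty$-structure on $A$.

A \emph{module} is a strictly unital $A_\infty$-module $P$ which is projective as a graded $\Omega_M\otimes\Lambda$-module. A \emph{weak equivalence} is a closed $A_\infty$-morphism inducing a quasi-isomorphism on $P_0=P/\Omega_M^{>0}P$. We write $\cK(\cA)$ for the localization of the category of modules at the weak equivalences.
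\end{definition}

If $\cA'$ is a curved dg-algebra, the bar resolution shows that strict modules give the same category $\cK(\cA')$. In that case $\cA\otimes\cA'$ is again a weakly curved algebra. Its $m_0$ and $m_1$ are the sums of those of the factors, and for $k\ge2$ its $m_k$ is the tensor product of $m_k$ with the iterated product of $\cA'$.

Pullback, and tensor product with strict modules, are defined on the ordinary categories of modules and preserve weak equivalences. They therefore pass to the localizations with all coherences.

\begin{proposition}\label{curvedcrystal}
Let $\cA$ be a weakly curved algebra on $M$.
\begin{enumerate}
\item The de Rham complex gives a symmetric monoidal equivalence $\D(M)\simeq\cK(\Omega_M\otimes\Lambda)$, and $\cK(\cA)$ is a crystal on $M$.
\item The functor $P\mapsto P_0$ induces $\cK(\cA)\otimes_{\D(M)}\Q(M)\simeq\Mod(A)$. In particular $\cK(\cA)$ is dualizable.
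\item The formation of $\cK(\cA)$ commutes with pullback in $M$. For $\cA'$ a curved dg-algebra, $\cK(\cA)\otimes_{\D(M)}\cK(\cA')\simeq\cK(\cA\otimes\cA')$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $A_+$ be the quotient of $A$ by the span of its unit. A module structure on $\Omega_M\otimes P_0$ is a collection of operators
\[\textstyle\bigwedge^iT_M\otimes A_+^{\otimes j}\otimes P_0\to P_0 .\]
The one with $(i,j)=(0,0)$ is the differential, the one with $(i,j)=(1,0)$ is a connection, and the others are $\cO_M$-linear. The module equation expresses the commutator of each operator with the differential as a polynomial in the operators.

So modules are dg-modules over the dg-algebra $\cD_\cA$ freely generated by the operators with $(i,j)\neq(0,0)$, subject to linearity and the Leibniz rule. This is the cobar construction on $\mathsf C=\bigwedge T_M\otimes T^c(A_+[1])$. The complex of $A_\infty$-morphisms from $P$ to $P'$ is $\Hom_{\cD_\cA}(\cD_\cA\otimes\mathsf C\otimes P_0,P_0')$, whose source is the standard cofibrant resolution of $P_0$. Hence $\cK(\cA)=\Mod(\cD_\cA)$.

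Filter $\cD_\cA$ increasingly by the number of factors $T_M$. The bottom step is the dg-envelope $A^{\mathrm{dg}}$ of $A$. Since $m_0\in\Omega_M^{>0}\cA$, the curvature disappears from the associated graded, and Koszul duality gives
\[\gr\cD_\cA\simeq\Sym(T_M)\otimes A^{\mathrm{dg}}.\]
For $\cA=\Omega_M\otimes\Lambda$ this shows that $\cD_\cA\to\cD_M\otimes\Lambda$ is a quasi-isomorphism. Colimits of modules are computed on $P_0$, so the action of $\D(M)$ is continuous. This proves (a).

The functor $\cK(\cA)\to\Q(M)$ is monadic and $\D(M)$-linear. Its left adjoint $\cD_\cA\otimes-$ is also linear, as one checks on the associated graded. So $\cK(\cA)\otimes_{\D(M)}\Q(M)$ is monadic over $\Q(M)\otimes_{\D(M)}\Q(M)$, the category of bimodules supported on the diagonal. Restricting to the diagonal, it is monadic over $\Q(M)$, with monad $\mathbf R\!\Hom_{\cO_M\otimes\cO_M}(\cO_M,\cD_\cA)$.

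The functor in (b) induces the map of monads from $A^{\mathrm{dg}}$ given by the inclusion $A^{\mathrm{dg}}\subset\cD_\cA$. In \'etale coordinates, the target is the Koszul complex of commutators with the coordinates. On $\gr\cD_\cA$ these act as the partial derivatives of $\Sym(T_M)$. So the map is a quasi-isomorphism by the Poincar\'e lemma. This proves (b), and (c) follows from (b) and Reminders \ref{remcrystals}.
\end{proof}

\subsection{Unipotent families}

\begin{definition}\label{defweight}
A \emph{weight} on $A$ consists of an extra grading of $V$ by subbundles and an integer $\kappa>0$. We give $\beta$ weight $-2\kappa$, $\Omega^1_M$ weight $2\kappa$ and $\Omega_n$ weight $0$. We require:
\begin{itemize}
\item[(W)] in each cohomological degree the weights of $A$ are bounded above, and in positive degrees they are negative.
\end{itemize}
A weakly curved algebra $\cA=\Omega_{M\times\Delta^n}\otimes A$ on $M\times\Delta^n$ is \emph{unipotent} if its structure is the sum of $d_\Delta$, an $A_\infty$-structure of weight zero on $A$, and terms of positive weight. A \emph{gauge equivalence} is a strictly unital curved $A_\infty$-isomorphism $(g_k)_{k\ge0}$ equal to the identity modulo positive weight. A bar denotes reduction modulo $\Omega_M^{>0}$.
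\end{definition}

By (W), sums of terms of fixed degree and increasing weight are finite. Moreover $g_0$ has positive form degree, so it is nilpotent. Thus a gauge equivalence induces an equivalence on modules.

The normalized Hochschild cochains of positive weight form a pronilpotent Lie algebra. Integrating along the rays from a vertex of $\Delta^n$ therefore gives a gauge equivalence $g\colon\cA\to\mathrm{pr}^*\cA'$, where $\cA'$ is the fiber of $\cA$ at that vertex.

\begin{lemma}\label{constantmodules}
Let $\cA$ be unipotent.
\begin{enumerate}
\item The essential image $\cK^c(\cA)$ of $g^*\mathrm{pr}^*\colon\cK(\cA')\to\cK(\cA)$ does not depend on $\cA'$ or $g$. It is a crystal on $M$, compatible with pullback in $M$. Every simplicial map $\Delta^m\to\Delta^n$ induces an equivalence on $\cK^c$.
\item If $\bar\cA$ is uncurved, then $P\in\cK^c(\cA)$ if and only if the dg $\Omega_n$-module $\bar P$ is a constant object of $\DMod(\Delta^n)$.
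\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (b) for the subcategory defined by a given $g$. Let $P$ be an $\cA'$-module. The reduction of $g^*\mathrm{pr}^*P$ is $\Omega_n\otimes P_0$, with differential twisted by the Maurer--Cartan element $\bar g_0$. This is an exact continuous functor of the $A$-module $P_0$. To show that it is constant we may therefore take $P_0=A$.

Filter $\Omega_n\otimes A$ by weight. The graded pieces are constant, because $\bar g_0$ has positive weight. By (W), each cohomology $D$-module is then a union of finite extensions of subquotients of trivial connections. On affine space such a module is a sum of trivial connections, so the complex is constant.

It follows that the conservative functor
\[\cK(\cA')\otimes\DMod(\Delta^n)\simeq\cK(\cA)\to\DMod(\Delta^n),\qquad P\mapsto\bar P,\]
has the form $F\otimes\Id$. Hence it detects constancy, which is (b).

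Applying (b) to a gauge equivalence between two constant families gives the independence in (a). The other assertions follow by pulling back $g$.
\end{proof}

\section{The formal Darboux stack}\label{secdarboux}

\subsection{Formal neighborhoods}

\begin{definition}
For $M\in\Sm$, let $\Symp(M)$ be the $\infty$-groupoid of perfect complexes $T$ with a nondegenerate $2$-form of degree $-1$.

Give $\Omega_M$ its Hodge filtration. Let $\Form(M)$ be the $\infty$-groupoid of pairs $(O,\omega)$ of the following kind. The first entry is a complete nonnegatively filtered commutative $\Omega_M$-algebra such that $\gr(O\otimes_{\Omega_M}\cO_M)$ is free on a perfect complex $T^\vee$ in filtration degree one. The second is a closed $2$-form of degree $-1$ on $O$ relative to $\Omega_M$, whose constant term is nondegenerate on $T$.
\end{definition}

Forms are computed in complete filtered algebras. Taking constant terms gives a symmetric monoidal map $\Form\to\Symp$.

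\begin{proposition}\label{formalnbhd}
A $(-1)$-shifted symplectic derived Artin stack $X$ determines a map $X\to\Form$, $x\mapsto(O_x,\omega_x)$, lifting its tangent complex. This map is compatible with formally \'etale symplectic morphisms.
\end{proposition}

\begin{proof}
For $x\colon M\to X$, let $\cJ$ be the category of arrows $M'\to\Spec B$ over the arrow $x$, with $M'\in\Sm$ and $B$ connective. Let $O'$ be the Hodge-completed derived de Rham algebra of $M'$ over $B$. It is an $\Omega_{M'}\otimes B$-algebra with $\gr O'=\Sym(\LL_{M'/B}[-1])$. Put $O_x=\lim_\cJ O'$, which is functorial in $x$. We claim that for all $i,q$,
\begin{equation}\label{limit}
\Omega^i_M\otimes x^*\LL_X^{\otimes q}\simeq\lim_\cJ\ \Omega^i_{M'}\otimes\LL_B^{\otimes q}.
\end{equation}

The graded pieces of $\bigwedge^p\LL_{O'/\Omega_{M'}}$ are finite extensions of retracts of shifts of the terms on the right. So \eqref{limit} gives
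\[\textstyle\gr O_x=\Sym(\LL_{M/X}[-1]),\qquad\bigwedge^p\LL_{O_x/\Omega_M}\simeq\lim_\cJ\bigwedge^p\LL_{O'/\Omega_{M'}}.\]
By the second formula, the pullbacks of the symplectic form along $B\to O'$ define a closed form $\omega_x$. By the first, $O_x$ has generators $x^*\LL_X$, commutes with base change in $M$, and is unchanged by formally \'etale maps.

To prove \eqref{limit}, first fix $M'\to M$ and put $L=\LL_X|_{M'}$. Let $\cJ_{M'}$ be the category of factorizations $M'\to\Spec B\to X$, and let $\mathcal I$ be the category of maps from $L$ to connective modules. The functor $\cJ_{M'}^{\mathrm{op}}\to\mathcal I$, $B\mapsto\LL_B|_{M'}$, is left adjoint to the formation of split square-zero extensions. The diagonal $\mathcal I\to\mathcal I^q$ is left adjoint to the product. So restriction along either functor preserves limits.

For an exact functor $\Psi$ we have $\lim_{(L\to N)\in\mathcal I}\Psi(N)=\Psi(L)$. Indeed, the limit computes transformations from $\Map(L,-)$ to $\Psi$ on connective modules. Both functors are reduced and excisive, so they extend uniquely to bounded above modules \cite[\S17.2.1]{SAG}, where the Yoneda lemma applies. Using this in each of the $q$ variables gives, for all $M''\to M'$,
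\[\lim_{\cJ_{M'}}\ \Omega^i_{M''}\otimes\LL_B^{\otimes q}\simeq\Omega^i_{M''}\otimes\LL_X^{\otimes q}.\]
Finally, $\cJ\to\Sm_{/M}$ is a Cartesian fibration with fibers $\cJ_{M'}$. The limit over $\cJ$ is therefore the limit of these expressions over the twisted arrows $M''\to M'$ \cite{GHN}. They depend only on $M''$, so the limit is their value at $M$.
\end{proof}

\subsection{Linear models and the Darboux lemma}

\begin{definition}
A \emph{linear model} on $M$ is a bounded complex of vector bundles $(E,d_E)$ with a $2$-form $\omega_E$ of degree $-1$, which is a cocycle and pairs $E^i$ perfectly with $E^{1-i}$. As a graded bundle, $E=V\oplus V^\vee[-1]$ with $V=E^{\le0}$.

Linear models form a symmetric monoidal groupoid $\Lin(M)$. Let $\Ac(M)$ be the submonoid of acyclic ones. It acts on
\[\Lin_X=X\times_{\Symp}\Lin\]
over $X$. We write $\Lin_X(x)$ for the fiber over $x\colon M\to X$.
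\end{definition}

The space $\Lin_X(x)$ is nonempty Zariski locally on $M$. Indeed, represent $x^*\TT_X$ by a complex that is minimal at a given point, and represent the form by a cocycle. This cocycle is a perfect pairing at the point, hence nearby.

\begin{construction}\label{darbouxstack}
For $E\in\Lin(M)$, put $O_E^n=\Omega_{M\times\Delta^n}\hot\widehat{\Sym}(E^\vee)$ and $O_E=O_E^0$. Let $w$ be the grading in which $E^\vee$, $\Omega^1_M$ and $\Omega_n$ have weights $1$, $2$ and $0$.

A \emph{Darboux structure} is a continuous derivation $\delta$ of $O^n_E$ of degree one, extending the de Rham differential, such that
\[\delta^2=0,\qquad L_\delta\omega_E=0,\qquad\delta=d_E+d_\Delta+(\text{positive weight}).\]
It is \emph{linear} if it preserves $\Omega_{M\times\Delta^n}\otimes E^\vee$. As $n$ varies, the pairs $(E,\delta)$ form a simplicial groupoid. Its realization is the \emph{formal Darboux stack} $\Darb(M)$.

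Since $\Omega_n\simeq\C$, the triple $(O_E^n,\delta,\omega_E)$ defines a point of $\Form(M)$. We obtain a symmetric monoidal map
\begin{equation}\label{darbouxmap}
\Darb\to\Form\times_{\Symp}\Lin.
\end{equation}
\end{construction}

Let $\fn=\prod_{j>0}\fn_j$ be the Lie algebra of $\Omega_M$-linear derivations of $O_E$ of positive weight which preserve $\omega_E$. Once one Darboux structure $\delta$ on $O_E$ is fixed, the simplicial set of all of them is the Maurer--Cartan space $\MC_\bullet(\fn,\delta)$. For $\lambda\in\fn^0$, the isomorphism $e^\lambda$ is represented by the $1$-simplex $e^{s\lambda}\cdot\delta$.

\begin{proposition}\label{darboux}
The map \eqref{darbouxmap} is an equivalence. For $N\in\Ac(M)$, the simplicial set of linear Darboux structures on $N$ is contractible.
\end{proposition}

\begin{proof}
Fix a point of the target over $E$. Represent it by a cofibrant complete filtered algebra $O$ (see \cite[\S2]{CCN} for the model structure), a closed form $\omega$, a quasi-isomorphism $\phi_0$ from $E^\vee$ to the generators of $O$, and a homotopy $h_0$ between $\phi_0(\omega_E)$ and the constant term of $\omega$. Give $O$ the weight filtration $W^jO=\sum_p\Omega_M^{\ge p}\cdot F^{j-2p}O$.

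The algebras $(O_E,\delta)$ are cofibrant, since lifting problems for them can be solved one weight at a time. So the homotopy fiber of \eqref{darbouxmap} is the simplicial set of triples $(\delta,\phi,h)$. Here $\delta$ is a Darboux structure, $\phi\colon O_E^n\to O\hot\Omega_n$ is a map of dg-algebras lifting $\phi_0$, and $h$ is a homotopy between $\phi(\omega_E)$ and $\omega$ lifting $h_0$.

We construct such triples by induction on the weight. Start with arbitrary lifts of $\phi_0$ and $h_0$, and with $\delta=d_E+d_\Delta+\nabla$ for a connection $\nabla$ preserving $\omega_E$. Suppose that the equations
\[\delta^2=0,\qquad\phi\delta=d\phi,\qquad\phi(\omega_E)-\omega=dh\]
hold below step $j$. Their errors at step $j$ form a cocycle in $\mathfrak o_j\otimes\Omega_n$, where $\mathfrak o_j$ is the total complex of
\[\fn_j\longrightarrow\gr^j\Der_{\Omega_M}(O_E,O)\xrightarrow{\ v\mapsto L_v\omega_E\ }\gr^{j+2}\{\text{closed $2$-forms on }O\}.\]
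Changing the triple at step $j$ changes this cocycle by an arbitrary coboundary.

The complex $\mathfrak o_j$ is acyclic. To see this, replace $O$ by $O_E$, since $\phi_0$ induces a quasi-isomorphism of the associated graded algebras. By the Poincar\'e lemma we may then use strictly closed forms. The sequence becomes short exact, because $\omega_E$ identifies derivations with $1$-forms.

Thus the simplicial set of triples is the limit of a tower of trivial Kan fibrations, and is contractible. The second assertion follows from the same induction, using the acyclic complexes $\Omega_M^p\otimes\fsp(N)$.
\end{proof}

We obtain an $\Ac$-equivariant map $\Lin_X\to\Darb$, where $\Ac$ acts on $\Darb$ through linear Darboux structures.

\section{Matrix factorizations as a map from the formal Darboux stack}\label{secquant}

\subsection{Quantization}

\begin{reminders}[{\cite[\S6--7]{Kon}, \cite[Appendix]{CF}}]\label{formality}
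For a free graded commutative algebra on finitely many generators, there is an $L_\infty$-morphism $(\cU_j)_{j\ge1}$ from polyvector fields to normalized Hochschild cochains, with the following properties.
\begin{enumerate}
\item $\cU_1$ is the Hochschild--Kostant--Rosenberg map.
\item The arity $k$ part of $\cU_j$ is a sum over graphs with $j$ aerial vertices, $k$ boundary vertices and $2j+k-2$ edges, without loops or repeated edges. Each edge starts at an aerial vertex and differentiates its target. The coefficient of a graph is the integral of the product of the angle forms of its edges over a configuration space of dimension $2j+k-2$. This space consists of $j$ points in the upper half-plane and $k$ ordered points on the real line, modulo translations and dilations.
\item $\cU$ is equivariant under linear changes of generators. For $j\ge2$, $\cU_j$ vanishes if one argument is a linear vector field.
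\end{enumerate}
\end{reminders}

\begin{construction}\label{quantization}
Let $\delta$ be a Darboux structure on $O_E^n$. Trivialize $V$ locally, and write $\xi\in V^\vee$ and $p\in V[1]$ for the generators of $E^\vee$. Then $\delta=d+\{S,-\}$ for a unique $S(\xi,p)$ of degree zero without constant term.

The element $dS+\frac12\{S,S\}$ is central, so it is a differential form of degree one. The linear terms of $S$ have coefficients in $\Omega_M^{>0}$, so this form lies in the ideal $\Omega_M^{\ge2}$ and must vanish.

Let $\theta\in V[-1]$ be the generators of $A=\Sym(V[-1])\otimes\Lambda$. Regard $\xi$ as $\partial/\partial\theta$ and put
\[\widetilde S=\beta\,S(\xi,\beta^{-1}\theta).\]
This substitution turns the Poisson bracket into the Schouten bracket. So $\widetilde S$ is a Maurer--Cartan polyvector field on $A$, with coefficients in $\Omega_{M\times\Delta^n}$. With $\mu$ the commutative product, define
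\begin{equation}\label{mstructure}
m=d+\mu+\sum_{j\ge1}\frac1{j!}\,\cU_j(\widetilde S,\dots,\widetilde S).
\end{equation}
We fix the overall sign conventions so that \eqref{twisting} below holds with $+\beta f$.
\end{construction}

\begin{lemma}\label{welldefined}
Formula \eqref{mstructure} defines a unipotent weakly curved algebra $\cA_\delta$ on $M\times\Delta^n$, independent of the trivialization of $V$.
\end{lemma}

\begin{proof}
Extend $w$ by $w(\theta)=-1$ and $w(\beta)=-2$. Since $|\theta|\le1$, we have $w+\deg\le0$ on $A$, which gives (W). The weight zero part of $\widetilde S$ is the sum of the linear vector field $d_V$ and a constant bivector $\beta q$. All other terms have positive weight, and each weight contains finitely many monomials.

Fix the inputs of $m_k$. The output has a fixed degree, so its weight is bounded. Hence only finitely many monomials of positive weight contribute, at a bounded number of vertices. The field $d_V$ contributes only for $j=1$. Every edge leaving a $q$-vertex must differentiate an input or one of those monomials, so the number of $q$-vertices is also bounded. The sum is therefore finite.

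The curvature has degree two and nonnegative weight, so by (W) it has positive form degree. A change of trivialization acts linearly on $\widetilde S$ and adds a linear vector field with $1$-form coefficients. By Reminders \ref{formality}(c), this field only compensates for the change in $d$.
\end{proof}

By Lemma \ref{constantmodules}, the assignment $\delta\mapsto\cK^c(\cA_\delta)$ defines a map $\Darb\to\Crys$. We obtain a map with dualizable values
\[\sK\colon\Lin_X\longrightarrow\Darb\longrightarrow\Crys.\]

\subsection{Quadratic bundles and Clifford algebras}

\begin{lemma}\label{stabilization}
Let $\delta'$ be a linear Darboux structure. Then $\cA_{\delta'}$ is a curved dg-algebra, whose product is the Clifford product of its bivector $\beta q'$. For every $\delta$ we have $\cA_{\delta\oplus\delta'}=\cA_\delta\otimes\cA_{\delta'}$.
\end{lemma}

\begin{proof}
The polyvector $\widetilde S'$ is the sum of $\beta q'$, a linear vector field and a quadratic function $h$. The vector field contributes only through $\cU_1$.

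Consider a graph with $j$ vertices labelled by $\widetilde S$, $a$ labelled by $q'$, $b$ labelled by $h$, and $k$ boundary vertices. No edge joins the first group to the second or third. The $q'$-vertices emit $2a$ edges, so the first group emits $2j+k-2+2b$ edges.

Suppose $2j+k\ge2$. The angle forms of the latter edges are pulled back from a configuration space of dimension $2j+k-2$, so a nonzero coefficient requires $b=0$. Both edges of each $q'$-vertex then end on the boundary. The integral over the position of such a vertex does not depend on the two ordered endpoints, by invariance under translations and dilations. By Fubini's theorem, these vertices contribute exactly the iterated Moyal product for $\beta q'$, which is the Clifford product.

If $2j+k<2$, the edge count forces $j=k=0$ and $b=1$. Then $a=0$, as there are no repeated edges. This graph gives the curvature $h$.
\end{proof}

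The family $\cA_{\delta'}$ varies only in $m_0$ and $m_1$, so it can be trivialized by a gauge equivalence of curved dg-algebras. Tensoring with a trivialization of $\cA_\delta$ shows that tensor products preserve the subcategories $\cK^c$. By Proposition \ref{curvedcrystal}(c), we get a symmetric monoidal map $\Ac\to\Crys$ along which $\sK$ is equivariant.

\begin{construction}\label{cliffordstack}
For $N\in\Ac(M)$, the bundle $Q_N=N^0/dN^{-1}$ carries a nondegenerate quadratic form. A \emph{spin structure} on $N$ consists of a $\Z/2$-graded bundle $\mathbb S$, an isomorphism $\Cl(Q_N)\cong\End(\mathbb S)$, and an even isomorphism of modules $\mathbb S\cong\mathbb S^\vee$. Here $\Cl(Q_N)$ acts on the dual through the graded anti-automorphism $v\mapsto\sqrt{-1}\,v$.

Spin structures exist \'etale locally exactly when $4$ divides $\rk Q_N$. They then form a torsor under the Picard stack $\cL$ of $\Z/2$-graded line bundles with trivialized square. Under tensor product, pairs $(N,\mathbb S)$ form a commutative monoid $\Ac^{\mathrm{spin}}$. The \emph{Clifford stack} is the quotient of \'etale sheaves of commutative monoids
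\[\Cliff=\Ac/\Ac^{\mathrm{spin}}.\]
The part of $\Ac$ of rank divisible by $4$ is $\Ac^{\mathrm{spin}}/\cL$. So $\Cliff$ is a group stack with identity component $B\cL$, and
\[\pi_0\Cliff=\Z/4,\qquad\pi_1\Cliff=\Z/2,\qquad\pi_2\Cliff=\mu_2 .\]
\end{construction}

\begin{lemma}\label{cliffordaction}
The monoidal map $\Ac\to\Crys$ factors through $\Cliff$.
\end{lemma}

\begin{proof}
A linear Darboux structure $\delta'$ on $N$ induces a metric connection on $Q_N$. The projection $N^{\le0}\to Q_N$ induces a map of curved dg-algebras
\[\cA_{\delta'}\to\Omega_{M\times\Delta^n}\otimes\Cl(Q_N),\]
which is a quasi-isomorphism modulo forms of positive degree. The curvature of the target lies in $\bigwedge^2Q_N=\mathfrak{so}(Q_N)$, so it is the curvature of this connection.

A spin structure $\mathbb S$ has a unique connection compatible with Clifford multiplication and with its pairing. This connection makes $\mathbb S$ a module over $\cA_{\delta'}$, which lies in $\cK^c$ by Lemma \ref{constantmodules}(b). By Proposition \ref{curvedcrystal}(b) and Morita theory, it defines an equivalence $\D(M)\simeq\cK^c(\cA_{\delta'})$. The construction commutes with tensor products, so it trivializes the monoidal map on $\Ac^{\mathrm{spin}}$.
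\end{proof}

\subsection{Comparison with matrix factorizations}

Let $(U,G,f)$ be as in Notations \ref{charts}, and put $X=\dCrit([U/G],f)$. A point $x\colon M\to X$ gives a $G$-torsor $\widetilde M\to M$ and an equivariant map $u\colon\widetilde M\to U$. The \emph{crystal of matrix factorizations} $\MF^\infty([U/G],f)$ assigns to $x$ the category of weak invariants
\begin{equation}\label{MFcrystal}
\bigl(\MF^\infty(U,f)\otimes_{\D(U)}\D(\widetilde M)\bigr)^G .
\end{equation}
This is the category of matrix factorizations on $[U/G]\times_{[U/G]_\dR}M_\dR$. For trivial $G$ it is the crystal of \cite{HHR2}. The linear model
\[E=[\,\fg\to T_U\xrightarrow{\mathrm{Hess}f}T_U^\vee\to\fg^\vee\,],\qquad V=[\fg\to T_U],\]
defines a section $b_U\colon X\to\Lin_X$.

\begin{proposition}\label{comparison}
There is an equivalence of crystals $\sK(b_U)\simeq\MF^\infty([U/G],f)$, natural for isomorphisms and \'etale localization of charts. When a flat quadratic bundle is added to the chart, it identifies Lemma \ref{stabilization} with the Thom--Sebastiani equivalence.
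\end{proposition}

\begin{proof}
\emph{Step 1: the Darboux structure.} Let $R=(\Omega_{\widetilde M}\hot\cO(U))^G$, completed along the graph of $u$. This is the standard model for the de Rham algebra of $M$ over $[U/G]$, that is, for the algebra attached to $M\to[U/G]$ in the proof of Proposition \ref{formalnbhd}.

On $X$, the section $df$ of $\LL_{[U/G]}$ is trivialized, and the symplectic form is the de Rham differential of this trivialization. The limits \eqref{limit} transport the trivialization to $O_x$. It defines a map from the Koszul algebra of $df$ on $\TT_{R/\Omega_M}$ to $O_x$, carrying the canonical form to $\omega_x$. This map is an equivalence because it is one on generators.

Choose an isomorphism of filtered graded $\Omega_{M\times\Delta^n}$-algebras
\[R^n:=R\hot\Omega_n\cong\Omega_{M\times\Delta^n}\hot\widehat{\Sym}(V^\vee)\]
inducing the identity on $V^\vee$. One exists, given by a connection on $\widetilde M$ and formal coordinates. As $n$ varies, the choices form a torsor under a contractible simplicial group. Each choice represents $b_U(x)$ by the Darboux structure $\delta$ which is the cotangent lift of the differential of $R^n$, plus $\{f,-\}$. In particular, $\widetilde S$ has degree at most one in $\theta$.

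\emph{Step 2: a twisting cochain.} Let $\tau=\sum\xi^i\theta_i$ be the tautological element of $R^n\hot\cA_\delta$, the tensor product being taken over differential forms. We claim that
\begin{equation}\label{twisting}
\sum_{k\ge0}m_k(\tau,\dots,\tau)=\beta f,
\end{equation}
where $m_1$ includes the differential of $R^n$.

We have $\mu(\tau,\tau)=0$, and $\cU_1$ contributes $\widetilde S=\beta f-\delta\tau$. In a graph contributing to $\cU_j$, every vertex receives at most one edge. So $2j+k-2\le j+k$, and $j\le2$.

For $j=2$, the aerial vertices point to each other and each boundary vertex receives one edge. Evaluating on $\tau$ antisymmetrizes the inputs, which amounts to integrating over all positions of the boundary points, in any order. Each boundary point then contributes a constant factor. What remains is the integral of $d\varphi_{12}\wedge d\varphi_{21}$ over configurations of two aerial points. It vanishes, because exchanging the points preserves the orientation and negates the form. This proves \eqref{twisting}.

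\emph{Step 3: Koszul duality.} Define $\Fact(R,f)$ as in Definition \ref{defcurved}, using modules $R\hot P_0$ with $d^2=\beta f$ and weak equivalences detected on $P_0$. The proof of Proposition \ref{curvedcrystal} applies with $\Sym V$ in place of $T^c(A_+[1])$. So $\Fact(R,f)$ is a crystal, equal to $\Mod(\cD_R)$ for a cobar algebra $\cD_R$, and its pullback to $\Q(M)$ is $\Fact(\bar R,f)$.

By \eqref{twisting}, twisting $R^n\hot P$ by $\tau$ defines a functor
\[\cK(\cA_\delta)\to\Fact(R^n,f)=\Fact(R,f)\otimes\DMod(\Delta^n).\]
For $n=0$ it is restriction along a map $\cD_R\to\cD_{\cA_\delta}$. Filter both algebras increasingly, giving $T_M$ degree two and $V$ degree one. A graph with $j$ aerial and $k$ boundary vertices raises the degree in $\theta$ by at most $2-j-k$, and $m_0$ has positive form degree. So only $\mu$ and $d_V$ survive in the associated graded. There the map is induced by the Koszul quasi-isomorphism from $\Sym V$ to the bar construction of $\Sym(V[-1])$. Hence the functor is an equivalence for $n=0$.

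For any $n$, setting $\xi=0$ in \eqref{twisting} shows that $\bar\cA_\delta$ is uncurved. The reduction of the twisted module modulo $\Omega_M^{>0}$ and $\xi$ is $\bar P$. By Lemma \ref{constantmodules}(b), the functor therefore sends $\cK^c(\cA_\delta)$ to constant objects. We get $\sK(b_U)(x)\simeq\Fact(R,f)$, coherently in the choices of Step 1.

\emph{Step 4: factorizations.} By Kashiwara's lemma, \eqref{MFcrystal} is the category of equivariant factorizations on $\widetilde M\times U$ with a flat connection along $\widetilde M$, localized at the maps that become equivalences on the graph of $u$. The assignment $F\mapsto(\Omega_{\widetilde M}\hot F)^G$ is a $\D(M)$-linear functor from it to $\Fact(R,f)$, natural in $M$.

To see that it is an equivalence, we may trivialize the torsor and apply $-\otimes_{\D(M)}\Q(M)$. The source then consists of $\fg$-equivariant factorizations on the completion of $M\times U$ along the graph, and the functor is the Chevalley--Eilenberg complex. On both sides, restriction to the graph is continuous and conservative.

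Locally, let $\mathrm{Kos}$ be the Koszul factorization of the graph, as in \cite{Dyc}. Up to a shift and a line bundle, the induced object $U(\fg)\otimes\mathrm{Kos}$ corepresents restriction on the source. Its image corepresents restriction on the target, by exactness of the Chevalley--Eilenberg resolution. So the two monads on $\Q(M)$ agree, and the functor is an equivalence.

Every step is natural in the chart. When a quadratic bundle is added, the twisting cochain is $\tau\otimes1+1\otimes\tau'$. By strict unitality, it takes a tensor product of modules to the tensor product of the corresponding factorizations.
\end{proof}

We now return to an arbitrary $X$.

\begin{lemma}\label{fiber}
Let $x\in X(\C)$, let $E=H^*(\TT_x)$, and let $S$ be a Hamiltonian representing $O_x$. Let $f_x$ be the restriction of $S$ to the formal disc $\widehat{V^0}$ in $V^0=H^0(\TT_x)$. Then $\sK(E)=\Mod(A)$ is monadic over $\MF^\infty(\widehat{V^0},f_x)$.
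\end{lemma}

\begin{proof}
Give the variables $\xi$ and $\theta$ attached to $V^{-i}$ ghost numbers $i$ and $-i$. Contractions preserve ghost number. Since $S$ has degree zero, the ghost number of a monomial of $\widetilde S$ equals its degree in $\theta$. It is thus nonnegative, and is zero only for the monomials of $\beta f_x$.

Elements of $A$ have ghost number $\le0$, with equality on $\Sym(V^0[-1])\otimes\Lambda$. So on inputs from this subspace only $f_x$ contributes, and the subspace is the $A_\infty$-subalgebra attached to $f_x$. Its modules are $\MF^\infty(\widehat{V^0},f_x)$ by Proposition \ref{comparison}. Restriction of scalars is monadic.
\end{proof}

\section{Gluing matrix factorizations}\label{secgluing}

\subsection{Contractibility up to isotopy}

For $x\colon M\to X$, let $\cE(x)$ be the action category of $\Ac(M)$ on $\Lin_X(x)$. A morphism $b\to b'$ is an equivalence $b\oplus N\simeq b'$. Equivalently, it is an isometric chain map $E\to E'$ together with a homotopy making it compatible with the identifications of $E$ and $E'$ with $x^*\TT_X$. The classifying space of $\cE(x)$ is the fiber of $\Lin_X/\Ac\to X$.

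Let $\cE_n(x)$ be the full subcategory of $\cE(x|_{M\times\Delta^n})$ on the objects pulled back from $M$. The following is a linear analogue of the main theorem of \cite{HHR1}.

\begin{proposition}\label{contractible}
If $\Lin_X(x)$ is nonempty, the classifying space of the simplicial category $\cE_\bullet(x)$ is contractible.
\end{proposition}

\begin{proof}
It is the classifying space of the $\infty$-category with mapping spaces $|\Map_{\cE_\bullet(x)}(b,b')|$. Given $b$ and $b'$, we will find $N$ such that
\[|\Map_{\cE_\bullet}(b,b')|\to|\Map_{\cE_\bullet}(b,b'\oplus N)|\]
factors up to homotopy through a contractible space. The $\infty$-category is then filtered, hence weakly contractible \cite[\S5.3.1]{HTT}.

Put $H=\Hom(E,E')$ and $B=(\bigwedge^2E^\vee)[-1]$. Consider the set of pairs
\[(\phi,\eta)\in Z^0H\times B^{-1}\quad\text{with}\quad d\eta=\omega_E-\phi^*\omega_{E'}.\]
It maps to the space of morphisms $E\to E'$ that preserve the forms up to homotopy. Let $Y$ be the homotopy fiber over the point determined by $b$ and $b'$.

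Choosing first $\phi$ and then $\eta$ exhibits $Y$ as a tower of two torsors. Their groups are the Dold--Kan spaces of the stupid truncations $H^{<0}[-1]$ and $B^{<-1}[-2]$. Over $M\times\Delta^\bullet$ these groups are tensored with $\cO(\Delta^\bullet)$, whose realization is zero. So $|Y(M\times\Delta^\bullet)|$ is contractible.

For acyclic $N$, choose a primitive $\eta_N$ of $\omega_N$. A morphism $b\to b'\oplus N$ is then a point of $Y$ together with a chain map $\psi\colon E\to N$ such that $\psi^*\eta_N=\eta$.

Let $a\colon E\to C$ be the inclusion into the cone of $\Id_E$, and let $h$ be the standard contraction of $C$. Take $N=C\oplus C^\vee[-1]$, with $\eta_N$ the pairing $\langle h-,-\rangle$ between the two summands. For a chain map $c\colon E\to C^\vee[-1]$, the form $(a,c)^*\eta_N$ is the antisymmetrization of $\langle ha-,c-\rangle$. Since $ha(E)$ freely generates $C$, this bilinear form is arbitrary. We can therefore choose $c(\eta)$, linear in $\eta$, with $(a,c(\eta))^*\eta_N=\eta$.

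This defines a map $Y\to\Map(b,b'\oplus N)$. The space $\Map(b,b')$ is the locus $\eta=0$ in $Y$. On it, the family $\psi=(sa,0)$ is an $\A^1$-homotopy from the stabilization map to the map just defined.
\end{proof}

\begin{corollary}\label{descent}
Let $\cG$ be a Zariski sheaf on $\Sm$ such that each $\cG(M)\to\cG(M\times\Delta^n)$ is an inclusion of components on path spaces. Restriction identifies $\Map(X,\cG)$ with the space of those maps $\Lin_X/\Ac\to\cG$ which send every morphism of every $\cE_n(x)$ to a path pulled back from $M$.
\end{corollary}

\begin{proof}
The functor $\cE_0(x)\to\cE_n(x)$ is essentially surjective. So the space of lifts of $\cE_n(x)\to\cG(M\times\Delta^n)$ to $\cG(M)$, extending the given map on $\cE_0(x)$, is empty or contractible. It is nonempty exactly under the stated condition. Being unique, the lifts are functorial in $n$ and $x$, and define a map $|\cE_\bullet|\to\cG$.

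By Proposition \ref{contractible}, $|\cE_\bullet|\to X$ is a monomorphism, and it is Zariski locally surjective. So the map extends uniquely to $X$. Conversely, a map $X\to\cG$ supplies such lifts, and uniqueness shows that the two constructions are inverse.
\end{proof}

The hypothesis holds for $\cG=\Crys$, since $\cC\to\cC\otimes\DMod(\Delta^n)$ is fully faithful. In this case a path is pulled back from $M$ if and only if the corresponding functor preserves constant objects.

\subsection{Categorical orientation data}

\begin{definition}\label{deforientation}
\emph{Categorical orientation data} on $X$ is an $\Ac$-equivariant map $\sigma\colon\Lin_X\to\Cliff$. We write $\Ori_X\to X$ for the presheaf whose fiber over $M\to X$ is the space of equivariant maps $\Lin_X\times_XM\to\Cliff$.
\end{definition}

\begin{lemma}\label{describeorientation}\leavevmode
\begin{enumerate}
\item $\Ori_X$ is a $\Cliff$-torsor over $X$, trivialized by any section of $\Lin_X\to X$. In particular, a chart has a canonical orientation, for which $\sigma(b_U)$ is trivial.
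\item Categorical orientation data amount to a locally constant function $X\to\Z/4$, a square root of $K_X$, and a trivialization of the resulting $2$-gerbe, of class $\beta_3\in H^3(X,\Z/2)$.
\item If $X$ is Deligne--Mumford, all categorical orientation data in the sense of \cite{HHR2} come from data in the above sense.
\end{enumerate}
\end{lemma}

\begin{proof}
The homotopy sheaves of $B\Cliff$ are finite and constant, so $B\Cliff$ is $\A^1$-invariant. By Corollary \ref{descent}, the map $\Lin_X/\Ac\to B\Cliff$ and its nullhomotopies descend uniquely to $X$. This gives (a). By cdh descent for \'etale cohomology, it does not matter whether we regard such torsors on $\Sm$ or on all schemes over $X$.

For (b), climb the Postnikov tower of $\Cliff$. The virtual rank of $V=E^{\le0}$ modulo $4$ is an equivariant map to $\pi_0\Cliff$. So the first stage is trivial, with sections the functions $X\to\Z/4$.

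For $Q_N$ of rank divisible by $4$, the action of the volume element identifies the two local classes of spin structures with the two orientations of $Q_N$. On the other hand, $(\det V)^{-1}$ is a square root of $K_X$, and adding $N$ multiplies it by $\det Q_N$. So the second stage is the gerbe of square roots of $K_X$. The last stage is a $2$-gerbe banded by $\mu_2$.

For (c), recall that the Clifford stack of \cite{HHR2} parametrizes the categories $\MF^\infty(Q)$ together with the trivialization of their square defined by the isotropic subbundle $\{(v,\sqrt{-1}\,v)\}\subset Q\oplus Q$. A spinor bundle trivializes the category, and its pairing is the compatibility with the trivialization of the square. So $\Cliff$ maps to that stack. The map is surjective on $\pi_0$. It is bijective on $\pi_1$ and $\pi_2$, which on both sides are generated by the shift and by $-1$.

The assignment $(U,f)\mapsto b_U$ respects quadratic bundles and isotopies. Restricting along it gives an equivariant map from $\Ori_X$ to the torsor of \cite{HHR2}. On $\pi_0$, both torsors are trivialized by $\dim U$. So a section lifts as soon as its locally constant function is lifted to $\Z/4$.
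\end{proof}

\subsection{Isotopy invariance}

Let $b\in\Lin_X(x)$ and suppose that its linear model splits as $E=E_0\oplus N$, with $d_{E_0}=0$ and $N$ acyclic. We identify $\fsp(E)$ with the space of quadratic Hamiltonians. Call $\pi\in\fsp(E)^{-1}$ \emph{elementary} if its Hamiltonian lies in $(E_0^i)^\vee\cdot E^\vee$ for some $i$.

Let $v$ be the grading in which $(E_0^i)^\vee$ has weight $1$, $(E_0^{1-i})^\vee$ has weight $-1$, and the other summands have weight $0$. It preserves $d_E$ and $\omega_E$. For degree reasons, the second factor of $\pi$ lies in $(E^{2-i})^\vee$. So $\pi$ has positive $v$-weight.

In particular $g=\exp[d_E,\pi]$ is a well-defined automorphism of $E$, and $\exp[d_E+d_\Delta,s\pi]$ is a homotopy from the identity to $g$. Together they define a loop $\gamma_\pi$ at $b$ in $\Lin_X(x)$.

\begin{lemma}\label{unipotentloops}
For elementary $\pi$, the autoequivalence $\sK(\gamma_\pi)$ of the crystal $\sK(b)$ is isomorphic to the identity.
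\end{lemma}

\begin{proof}
Represent $b$ by a Darboux structure $\delta$. Then $\Phi=\exp[\delta,\pi]$ is an automorphism of $(O_E,\delta,\omega_E)$, and $\exp[\delta+d_\Delta,s\pi]$ is a homotopy from the identity to $\Phi$. Their linear parts define $\gamma_\pi$. By Proposition \ref{darboux}, $\Lin_X(x)$ is the fiber of $\Darb\to\Form$ over $O_x$. So the image of $\gamma_\pi$ in $\Darb(M)$ is the loop defined by $\Phi$.

Write $\Phi=g\,e^\lambda$ with $\lambda\in\fn^0$, and put $\delta'=e^\lambda\cdot\delta$. Our loop is the $1$-simplex $e^{s\lambda}\cdot\delta$, followed by the isomorphism $g\colon(E,\delta')\to(E,\delta)$.

Now change the weight to $w'=\kappa w+v$, with $\kappa>\max(3,\rk V^0)$ and $v(\beta)=0$. A Hamiltonian monomial whose derivation has $w$-weight $j\ge1$ contains at most $j+2\le3j$ generators. So that derivation has positive $w'$-weight. Hence the pronilpotent Lie algebra $\fn'$ of symplectic derivations of positive $w'$-weight contains both $\fn$ and $\pi$.

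On $A$ we have $w'+\kappa\deg\le\rk V^0<\kappa$. Indeed, the odd generators of degree one contribute at most $1$ each, and all other generators contribute at most $0$. So $w'$ satisfies (W).

Lemmas \ref{welldefined} and \ref{constantmodules} now apply with $w'$, and define a map
\[\MC_\bullet(\fn',\delta)\to\Crys(M).\]
It extends the previous map on $\MC_\bullet(\fn,\delta)$, since there the radial gauge equivalences are positive for both weights.

Consider the $1$-simplex $g_s\cdot\delta'$ of $\MC_\bullet(\fn',\delta)$, where $g_s=\exp(s[d_E,\pi])$. By Reminders \ref{formality}(c), $g_s$ is an isomorphism from the constant family to the algebra of this simplex. It is a gauge equivalence for $w'$. So this simplex induces the same equivalence of crystals as $g$.

Therefore $\sK(\gamma_\pi)$ is the image of the class of $\Phi$ in
\[\pi_1\MC_\bullet(\fn',\delta)=\exp H^0(\fn',\delta);\]
see \cite{Hin,Ber} for this formula. The class is trivial, because $\log\Phi=[\delta,\pi]$ is a coboundary in $\fn'$.
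\end{proof}

Let $\sigma$ be categorical orientation data. By Lemma \ref{cliffordaction}, $\sK$ and $\sigma$ are both equivariant along $\Ac\to\Cliff$. We therefore have a map
\[\sK\otimes\sigma^{-1}\colon\Lin_X/\Ac\longrightarrow\Crys.\]

\begin{proposition}\label{isotopy}
For every morphism $e\colon b\to b'$ in $\cE_n(x)$, the functor $(\sK\otimes\sigma^{-1})(e)$ preserves constant objects.
\end{proposition}

\begin{proof}
Stratify $M$ by finitely many smooth affine locally closed subschemes $j\colon M'\to M$ on which the cohomology sheaves of the tangent complex are locally free. Every object of a crystal on $M$ has a finite filtration whose graded pieces are obtained by applying the functors $j_*j^!$. Both $j_*$ and $j^!$ preserve constant objects and commute with $\D(M)$-linear functors. So we may assume that $M$ is a single stratum.

Choose a complement $E_0$ to the boundaries in the cycles of $E$. The form is nondegenerate on $E_0$, so $b=b_0\oplus N$ with $b_0$ minimal. Similarly $b'=b_0'\oplus N'$.

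Minimal models are isomorphic in $\Lin_X(x)$. Indeed, an equivalence between them is a strict isometry $\phi$ together with a cocycle $\eta\in B^{-1}$, in the notation of Proposition \ref{contractible}. By nondegeneracy, $\eta$ can be absorbed into a self-homotopy of $\phi$. We may thus take $b_0'=b_0$. The inclusions $\iota\colon b_0\to b$ and $\iota'\colon b_0\to b'$ are defined over $M$.

Now work over $M\times\Delta^n$. The chain map underlying $e\iota$ is $(\Id,\psi)\colon E_0\to E_0\oplus N'$. Since $N'$ is acyclic, $\psi=\sum_id\chi_i$ with $\chi_i\colon E_0^i\to N'^{\,i-1}$. The elements $\pi_i=\chi_i-\chi_i^\dagger$ are elementary, where $\dagger$ denotes the adjoint.

The adjoint of $d\chi_i$ kills the cycles of $N'$. So composing with $\gamma_{-\pi_i}$ subtracts $d\chi_i$ from $\psi$. After doing this for all $i$, we have a morphism with the same chain map as $\iota'$. The two differ by an element of $\pi_1\Aut_{\Symp}(E_0)=\fsp(E_0)^{-1}$, which is again a sum of elementary elements.

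Hence $e\iota\simeq\gamma\iota'$, where $\gamma$ is a product of loops $\gamma_\pi$. By Lemma \ref{unipotentloops}, applied over the smooth base $M\times\Delta^n$, we have $\sK(\gamma)\simeq\Id$ as a map of crystals on $M\times\Delta^n$. The loop $\sigma(\gamma)$ is pulled back from $M$, since $\Cliff$ is $\A^1$-invariant. So the functors attached to $\gamma$, $\iota$ and $\iota'$ are pulled back from $M$, and the same holds for $e$.
\end{proof}

\subsection{The gluing theorem}

\begin{theorem}\label{main}
Let $X$ be a $(-1)$-shifted symplectic derived Artin $n$-stack, locally of finite presentation over $\C$, with categorical orientation data $\sigma$. There is a crystal $\sM_{X,\sigma}$ on $X$ with an $\Ac$-equivariant equivalence
\[\sM_{X,\sigma}|_{\Lin_X}\otimes\sigma\simeq\sK,\]
and this pair is unique up to a contractible space of choices. The crystal is dualizable and compatible with formally \'etale symplectic maps. Moreover:
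\begin{enumerate}
\item On every chart,
\[\sM_{X,\sigma}|_{\dCrit([U/G],f)}\simeq\MF^\infty([U/G],f)\otimes\sigma(b_U)^{-1},\]
naturally in the chart and compatibly with adding flat quadratic bundles. The twist is trivial when $\sigma$ restricts to the canonical orientation.
\item Up to a Clifford twist, the fiber at $x\in X(\C)$ is the category of modules over an $A_\infty$-structure on $\Sym(H^{\le0}(\TT_x)[-1])\otimes\Lambda$, and is monadic over matrix factorizations of $f_x$.
\end{enumerate}
Without a choice of $\sigma$, there is such a crystal on $\Ori_X$.
\end{theorem}

\begin{proof}
By Proposition \ref{isotopy} and Corollary \ref{descent}, $\sK\otimes\sigma^{-1}$ descends uniquely to a map $X\to\Crys$. By Lemma \ref{smoothtest}, this is a crystal on $X$. It is dualizable by the same lemma and Proposition \ref{curvedcrystal}(b).

The construction uses only the presheaf $X$, its map to $\Form$, and $\sigma$. So it is compatible with formally \'etale symplectic maps, by Proposition \ref{formalnbhd}. It also applies to $\Ori_X$ with its tautological orientation. Finally, (a) is Proposition \ref{comparison} and (b) is Lemma \ref{fiber}.
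\end{proof}

\begin{remark}
The Clifford algebra of a constant quadratic form of rank two is Morita trivial. So changing the function $X\to\Z/4$ by $2$ gives an equivalent crystal. The global sections of $\sM_{X,\sigma}$ form a $2$-periodic Donaldson--Thomas category of $(X,\sigma)$.
\end{remark}

\begin{corollary}\label{openquestion}
Let $\phi$ be an automorphism of a Darboux chart $(U,f)$, with a homotopy from the induced symplectic automorphism of $\dCrit(U,f)$ to the identity. Then $\phi$ acts on $\MF^\infty(U,f)$ by tensoring with a shifted $2$-torsion line bundle. If $(\phi_t)$ is an $\A^1$-family of such data, then $\phi_t^*\simeq\phi_0^*$ for all $t$.
\end{corollary}

\begin{proof}
Give $X=\dCrit(U,f)$ its canonical orientation. The data define a loop at $b_U$ over the identity of $X$. By naturality in Theorem \ref{main}(a), this loop acts on $\MF^\infty(U,f)$ through its action on $\sigma(b_U)$, which is a section of $\cL$. The stack $\cL$ is $\A^1$-invariant.
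\end{proof}

\section{An oriented scheme without a gluing}\label{seccounter}

In this section categories are small and idempotent complete, and $\MF(U,f)$ denotes the compact objects of $\MF^\infty(U,f)$. Multiplication by functions gives an action of the structure sheaf of the classical critical locus on $\MF(U,f)$. By an action we mean a map to the sheaf of homotopy classes of endomorphisms of the identity functor.

\begin{definition}
Let $X$ be a $(-1)$-shifted symplectic derived scheme. A \emph{weak gluing} is an \'etale sheaf $\cC$ of $2$-periodic categories on $X$, with an action of $\cO_{t_0X}$, which is \'etale locally equivalent to $\MF(U,f)$ for some Darboux chart, compatibly with the actions.
\end{definition}

Any two Darboux charts become \'etale locally isomorphic after adding nondegenerate quadratic forms, by an isomorphism that is the identity on $t_0X$; see \cite[Thms.~2.20, 2.22]{Joy}, and \cite{HHR1} for the derived statement. Pullbacks along such isomorphisms commute with functions, and so do Kn\"orrer equivalences. Hence every gluing whose transition functors are built from these is a weak gluing. By Theorem \ref{main}(a), this applies to the compact objects of $\sM_{X,\sigma}$.

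\begin{construction}\label{example}
Let $\Sigma$ be a smooth projective curve with a nontrivial line bundle $\eta$ and an isomorphism $\eta^{\otimes2}\cong\cO_\Sigma$. Let $t$ be the coordinate on $\PP^1$. Put
\begin{align*}
U_+&=(\Sigma\times\A^1_{y_+})\times(\PP^1\smallsetminus\infty),& f_+&=t\,y_+^2,\\
U_-&=\Tot(\eta)\times(\PP^1\smallsetminus0),& f_-&=t^{-1}y_-^2.
\end{align*}
Here $y_-$ is the fiber coordinate on $\eta$, which is defined up to sign.

Over $\Sigma\times\mathbb G_m$, the zero sections identify both derived critical loci symplectically with $T^*[-1](\Sigma\times\mathbb G_m)$. Let $X$ be the $(-1)$-shifted symplectic derived scheme obtained by gluing them along this open set.
\end{construction}

The truncation $t_0X$ is finite over $X_{\mathrm{red}}=\Sigma\times\PP^1$, so it is projective. The Hessians in the variables $y_\pm$ vanish simply along the fibers $\Sigma_0$ and $\Sigma_\infty$. Hence
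\[K_X|_{X_{\mathrm{red}}}\cong K_{\Sigma\times\PP^1}^{\otimes2}(\Sigma_0+\Sigma_\infty)\cong\bigl(K_{\Sigma\times\PP^1}(\Sigma_0)\bigr)^{\otimes2}.\]
Square roots lift uniquely along nilpotent thickenings, so $K_X$ has a square root.

\begin{theorem}\label{counterexample}
The derived scheme $X$ of Construction \ref{example} admits no weak gluing. In particular $\beta_3\ne0$ for every square root of $K_X$.
\end{theorem}

\begin{proof}
Let $\cC$ be a weak gluing. By Kn\"orrer periodicity, it is locally $\MF(f_\pm)$ or $\MF(f_\pm+z^2)$. At the geometric generic point, these two cases are distinguished by whether indecomposable objects have odd endomorphisms. Since $X$ is irreducible, the same case occurs everywhere. After tensoring with $\MF(z^2)$ if necessary, we may assume that $\cC$ is locally $\MF(f_\pm)$.

Let $k$ be an algebraic closure of $\C(\Sigma)$, with Galois group $\Gamma$. Pull $\cC$ back to $\PP^1_k$ and fix a choice of $y_-$ over $k$. Since $\eta$ is nontrivial, some $\gamma_0\in\Gamma$ satisfies $\gamma_0y_-=-y_-$. We work in the \'etale stack associated with the homotopy categories of $\cC$. The group $\Gamma$ acts on it, and its stalks are triangulated.

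\emph{Step 1: lines.} Let $R$ be the henselian local ring at a closed point of $\A^1_k$. The stalk of $\cC$ is generated by the factorization $L_0=(y_+,ty_+)$, and
\[\End^*(L_0)=(R\otimes\Lambda)\langle\theta\rangle/(\theta^2-\beta t),\qquad|\theta|=1.\]
This is a graded principal ideal domain. So every object is a finite sum of shifts of $L_0$ and of torsion objects. Consequently, an object $L$ has $\End^0(L)\cong R$ if and only if it is $L_0$ or $L_0[1]$. The same holds at $\infty$.

Call $L$ a \emph{line} if all its stalks at closed points have this property. Away from $0$ and $\infty$, $\theta$ is invertible, so all lines are locally isomorphic there. The lines with prescribed isomorphism classes at $0$ and $\infty$ therefore form a $\mathbb G_m$-gerbe on $\PP^1_k$. By Tsen's theorem there is a global line $L$.

\emph{Step 2: an invariant of lines.} The solutions of $\theta^2=\beta t$ in $\End^1(L)$ form an \'etale double cover of $\A^1_k$. Choose one of its two sections $\theta$. Then $t^{-1}\theta$ extends over $\infty$, and has square $\beta t^{-1}$.

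In the stalk at $0$, form a triangle
\[L[-1]\xrightarrow{\theta}L\xrightarrow{a}Z\xrightarrow{b}L.\]
Up to a shift, $Z$ is the factorization $(t,y_+^2)$, so $\End^0(Z)=k[y_+]/(y_+^2)$. In terms of modules over $\End^*(L)$, the object $Z$ is the simple module and $ab$ is its nonzero self-extension. Thus $ab=c_0\,y_+$ with $c_0\ne0$, and $c_0$ does not depend on the choice of cone.

In a local model, $(L,\theta)$ is isomorphic to $L_0$ or $L_0[1]$ with plus or minus the standard odd endomorphism. These pairs are defined over $\C$, so $c_0\in\C^\times$. The same construction at $\infty$, applied to $t^{-1}\theta$, gives $ab=c_\infty\,y_-$ with $c_\infty\in\C^\times$. Put
\[\epsilon(L)=c_0c_\infty\in\C^\times.\]

Replacing $\theta$ by $-\theta$ negates both factors, so $\epsilon(L)$ is well defined. Replacing $L$ by $L[1]$ multiplies both factors by the same sign. The element $\gamma_0$ fixes $\C$, $t$ and $y_+$, and negates $y_-$. Therefore
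\begin{equation}\label{sign}
\epsilon(L[1])=\epsilon(L),\qquad\epsilon(\gamma_0L)=-\epsilon(L).
\end{equation}

\emph{Step 3: Galois conjugates of $L$.} For two lines $L$ and $L'$, Hilbert's Theorem 90 gives an isomorphism $\phi\colon L\to L'$ at the generic point. Near $0$, it is the product of $\theta^n$ and an isomorphism onto a shift of $L'$; call $n$ the order of $\phi$ at $0$. Define the order at $\infty$ in the same way, using $t^{-1}\theta$. At the other closed points, take twice the usual order of vanishing.

Let $d(L,L')$ be the sum of all the orders. It does not depend on $\phi$, because principal divisors have degree zero. It is additive under composition and is Galois invariant. So $\gamma\mapsto d(L,\gamma L)$ is a homomorphism $\Gamma\to\Z$. It vanishes, because $\Gamma$ is profinite.

Now take $L'=\gamma_0L$. Multiplying $\phi$ by a rational function makes it invertible away from $0$ and $\infty$. Multiplying further by a power of $\theta$, which has order $1$ at $0$ and $-1$ at $\infty$, makes it invertible at $0$. Since $d(L,L')=0$, it is then also invertible at $\infty$. Hence $\gamma_0L$ is isomorphic to $L$ or to $L[1]$, contradicting \eqref{sign}.

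So $X$ has no weak gluing. The assertion about $\beta_3$ follows from Theorem \ref{main} and Lemma \ref{describeorientation}.
\end{proof}

\end{document}
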